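\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm,fullpage}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}
\newtheorem{lem}{Lemma}
\theoremstyle{remark}
\newtheorem{remark}{Remark}
\newcommand{\LL}{\mathcal L}
\newcommand{\odd}{\mathrm{odd}}
\DeclareMathOperator{\re}{Re}

\begin{document}
\title[Critical zeros in degree two]{Beyond Pair Correlation in Degree Two: One Tenth of the Zeros of a Modular $L$-Function Lie on the Critical Line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The pair correlation method places two thirds of the zeros of the Riemann zeta-function on the critical line, but for an $L$-function of degree two the same count is negative. We replace the logarithmic derivative in that method by a ratio whose Dirichlet coefficients vanish until close to the square root of the conductor. We prove unconditionally that, for every holomorphic newform, at least $10.06\%$ of the zeros of its $L$-function are on the critical line and have odd order. The best earlier proportions known to us are $6.96\%$ unconditionally and $8.96\%$ under the generalized Ramanujan conjecture.
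\end{abstract}
\maketitle

\section{Introduction and Statement of the Main Results}

Let $f$ be a holomorphic newform of weight $k\ge2$, level $D$ and any nebentypus. For $s=\sigma+it$ with $\sigma>1$ write
\[ L(s)=\sum_{n\ge1}\lambda(n)n^{-s},\qquad 1/L(s)=\sum_{n\ge1}\mu_f(n)n^{-s} \]
for its $L$-function, normalized to have critical line $\sigma=1/2$. By Deligne's theorem $|\lambda(n)|,|\mu_f(n)|\le d(n)$. Let $N(T)$ count, with multiplicity, the zeros with ordinate in $(T,2T]$, so that $N(T)\sim (T/\pi)\log T$. Let $N^{\odd}(T)$ count the distinct zeros in this range which are on the critical line and have odd order. Implied constants may depend on $f$.

Montgomery \cite{Mon} used pair correlation to prove, on the Riemann Hypothesis (RH), that two thirds of the zeros of $\zeta(s)$ are simple. Baluyot, Goldston, Suriajaya and Turnage-Butterbaugh \cite{BGST} discovered that the method also detects critical zeros, provided all zeros lie in a narrow box. An argument found by Claude and verified by Alp\"oge and Furman \cite{AF} removed this hypothesis by studying the inertia of Weil's Hermitian form, and Lamzouri \cite{Lam} gave a second proof. Knausg\aa rd \cite{Kn} has since obtained $67.35\%$, and Xu \cite{Xu} has obtained $71.27\%$ for simple zeros on RH. Xu also reports that a proof of RH has been announced. We make no use of it.

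Much less is known in degree two. Hafner \cite{Haf} obtained a positive proportion of critical zeros by Selberg's method, and Bernard \cite{Ber} obtained $2.97\%$ by Levinson's method \cite{Lev}. Andersen and Thorner \cite{AT} reached $6.96\%$, and $8.96\%$ under the generalized Ramanujan conjecture. See also the study of short mollifiers in \cite{CFKLT}.

\subsection{Pair correlation in degree two}
The zeros of $L(s)$ are twice as dense as those of $\zeta(s)$, so Montgomery's function is known only on half the usual range. The count $2-4/3$ then becomes $2-13/6<0$. We keep the linear algebra of \cite{AF} in spirit, but change the form to which it is applied. This gives up the detection of simple zeros, and we do not improve any of the proportions for $\zeta(s)$. In return, the sums over primes become sums with one long automorphic variable, which can be treated beyond length $T$.

\subsection{Statements of results}

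\begin{theorem}\label{thm1}
As $T\to\infty$, we have $N^{\odd}(T)\ge(0.1006+o(1))N(T)$.
\end{theorem}

Summing dyadically, more than one tenth of the zeros up to height $T$ are on the critical line for large $T$. This applies to Ramanujan's $\tau$-function and to every elliptic curve over $\mathbb Q$.

Theorem \ref{thm1} is a numerical case of the next result. Fix
\begin{equation}\label{range}
0<w<\theta_0<\theta<\tfrac14,\qquad w<\tfrac{25}{128}.
\end{equation}
Let $P,R$ be smooth real functions on $\mathbb R$ such that $P=1$ on $(-\infty,\theta_0]$, $P=0$ on $[\theta,\infty)$, $R=0$ on $(-\infty,-w]$, and $R(x)+R(-x)=1$. Put
\begin{gather*}
\mathcal A(x)=\iint_{a\ge0,\ a+b\le x}\bigl(P(a)R'(b)-P'(a)R(b)\bigr)^2\,da\,db,\qquad
\mathcal B(x)=\int_0^x(x-a)P'(a)^2\,da,\\
S_2=\int_{-w}^w\mathcal A(x)\,dx,\qquad S_1=\int_0^{2w}\sqrt{\mathcal A(w-c)\mathcal B(c)}\,dc .
\end{gather*}

\begin{theorem}\label{thm2}
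With $\kappa=\frac12S_2+S_1+\bigl(\frac14S_2^2+S_1S_2\bigr)^{1/2}$, we have
\[ N^{\odd}(T)\ge(w-\kappa+o(1))N(T). \]
\end{theorem}

The arithmetic input is a mean value estimate for twists of length $T^{1/4-\varepsilon}$, with no loss from exceptional eigenvalues. From now on $\LL=\log T$.

\begin{theorem}\label{thm3}
Fix $0<\theta<1/4$ and $0<w<25/128$. For $m\le T^\theta$ let $v_m$ be smooth and supported in $[T^{-w},T^w]$, with $x^jv_m^{(j)}(x)\ll_j1$ for all $j\ge0$. Put
\[ a_t(n)=\sum_{ml=n,\ m\le T^\theta}\mu_f(m)\lambda(l)v_m(t/n). \]
Suppose that $\sum_n|a_t(n)|^2/n\le C+o(1)$ uniformly for $|\log(t/T)|\le\LL^{1/2}$. Then, for every fixed continuous $W\ge0$ with compact support in $(0,\infty)$,
\[ \int W(t/T)\Bigl|\sum_na_t(n)n^{-1/2-it}\Bigr|^2dt\le\Bigl(C\int W+o(1)\Bigr)T. \]
\end{theorem}

\begin{remark}
If $2w\le\theta_0$, then $S_1=0$, and the best $R$ gives the proportion $(1-1/\pi)w$, which is about $8.5\%$ as $w\to1/8$. The remaining gain comes from using test functions for which Theorem \ref{thm3} does not cover the whole form. The uncovered part is a product of two Dirichlet polynomials, and we bound it in trace norm.
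\end{remark}

\begin{remark}
Counting real zeros with a Hermitian form goes back to Hermite, Schur and Cohn, and for Weil's form to Bombieri \cite{Bom}. Splitting the function into two conjugate halves is an idea of Siegel and Levinson. Lemma \ref{mix} below is in the spirit of Venkatesh \cite{Ven}.
\end{remark}

\subsection{Outline for the paper}
Section \ref{sec2} reduces the count of zeros to two operator norms. Section \ref{sec3} evaluates the diagonal terms in these norms, and Section \ref{sec4} proves Theorem \ref{thm3}. Theorems \ref{thm1} and \ref{thm2} are deduced in Section \ref{sec5}. We call a quantity \emph{negligible} if it is $O(T^{-J})$ for a fixed $J$ which may be taken as large as we please.

\section{A Dimension Count for Zeros of Odd Order}\label{sec2}

\subsection{An elementary inequality}
For operators, $\|\cdot\|_2$ and $\|\cdot\|_1$ denote the Hilbert--Schmidt and trace norms.

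\begin{lem}\label{lin}
Let $\mathbf Y=\mathbf Y_2+\mathbf Y_1:H_1\to H_2$ be an operator between Hilbert spaces, and let $\delta>0$. Suppose that $2\re\langle\mathbf Yg_1,g_2\rangle\ge\delta\|g\|^2$ for all $g=(g_1,g_2)$ in a subspace of $H_1\oplus H_2$ of dimension $\nu$. Then
\[ \delta\nu\le\sqrt\nu\,\|\mathbf Y_2\|_2+\|\mathbf Y_1\|_1 . \]
\end{lem}

\begin{proof}
A nonzero $g$ in the subspace has $g_1,g_2\ne0$. Since $\|g\|^2\ge2\|g_1\|\|g_2\|$, we get $\|\mathbf Yg_1\|\ge\delta\|g_1\|$ on a space of dimension $\nu$. So $\mathbf Y$ has $\nu$ singular values at least $\delta$. The sum of the $\nu$ largest singular values is a norm, and Cauchy's inequality finishes the proof.
\end{proof}

\subsection{A substitute for the logarithmic derivative}
By the functional equation, there is a constant $c_0$ of modulus one such that
\[ \Xi(s)=c_0e^{-i\pi s/2}\bigl(\sqrt D/2\pi\bigr)^s\,\Gamma\bigl(s+\tfrac{k-1}2\bigr)L(s)
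\quad\text{satisfies}\quad \Xi(s)=\overline{\Xi(1-\bar s)}. \]
This function is entire and has polynomial growth in vertical strips. The function $K(z)=\int R'(x)T^{zx}dx$ is even, real on the real axis, and rapidly decreasing in vertical strips, and $K(0)=1$. Define
\[ Y(s)=-\frac1{2\pi i}\int_{(-1/8)}\frac{\Xi(s+z)}{\Xi(s)}K(z)\frac{dz}z . \]
Then $\Xi Y$ is entire. Replacing $z$ by $-z$ and taking the residue at $z=0$, we find
\begin{equation}\label{sym}
Y(s)+\overline{Y(1-\bar s)}=1 .
\end{equation}

Let $\sigma=5/4$, $t\asymp T$ and $\tau=t\sqrt D/2\pi$. For $\re z=-1/8$ and $|z|\le T^{1/3}$, Stirling's formula gives
\[ \frac{\Xi(s+z)}{\Xi(s)}=\tau^z\frac{L(s+z)}{L(s)}\bigl(1+O(|z|^2/T)\bigr). \]
On this line $\tau^zK(z)\ll_J|z|^{-J}$. Mellin inversion therefore gives
\begin{equation}\label{YU}
Y(s)=\frac{U_t(s)}{L(s)}+O(1/T),\qquad U_t(s)=\sum_l\frac{\lambda(l)}{l^s}R\Bigl(\frac{\log(l/\tau)}{\LL}\Bigr).
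\end{equation}
Put
\[ M(s)=\sum_m\frac{\mu_f(m)}{m^s}P\Bigl(\frac{\log m}\LL\Bigr),\qquad A_t=U_tM,\qquad B=LM-1 . \]
We then have the identity of Dirichlet series
\begin{equation}\label{ident}
U_t/L=A_t-A_tB+(U_t/L)B^2 .
\end{equation}
The coefficients of $U_t$ vanish up to $\tau T^{-w}$, and those of $B$ vanish up to $T^{\theta_0}$. Let $A_t^\flat$ and $B^\flat$ be the truncations of $A_t$ at $T^2$ and of $B$ at $T^{1/2}$. By \eqref{range} and \eqref{ident}, for large $T$,
\begin{equation}\label{agree}
U_t/L\ \text{ and }\ A_t^\flat(1-B^\flat)\ \text{ have the same coefficients for } n\le eT^{1+w}.
\end{equation}

Fix a small $\eta>0$. Choose smooth $\Omega,\Omega_0:\mathbb R\to[0,1]$ supported in $[1-\eta,2+\eta]$, with $\Omega=1$ on $[1,2]$ and $\Omega_0=1$ on the support of $\Omega$. Define
\[ \alpha(u)=\frac1{2\pi}\int\Omega\Bigl(\frac tT\Bigr)A_t^\flat(\tfrac12+it)e^{itu}dt,\qquad
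\beta(u)=\frac1{2\pi}\int\Omega_0\Bigl(\frac tT\Bigr)B^\flat(\tfrac12+it)e^{itu}dt, \]
and put $m_\alpha(u)=\int_{-\infty}^u|\alpha|^2$, $m_\beta(u)=\int_{-\infty}^u|\beta|^2$ and $X=(1+w)\LL$.

All coefficients $c_t(n)$ that occur satisfy $\partial_t^jc_t(n)\ll_j n^\varepsilon T^{-j}$. Integration by parts shows that the $n$th term of a transform of this kind is
\begin{equation}\label{local}
\ll_J n^{-1/2+\varepsilon}\,T\,(1+T|u-\log n|)^{-J}.
\end{equation}
In particular, $\alpha(u)$ for $u\le(1-w)\LL-O(1)$, and $\beta(u)$ for $u\le0$, are negligible and decay rapidly as $u\to-\infty$.

\subsection{The count}

\begin{lem}\label{count}
There is an integer $\nu\ge0$ such that
\begin{gather}
\nu\ge(1+w+o(1))\frac{T\LL}{2\pi}-\frac{N(T)+N^{\odd}(T)}2,\label{nu1}\\
(1-o(1))\nu\le\sqrt\nu\Bigl(\int_0^Xm_\alpha(u)\,du\Bigr)^{1/2}+\int_{\mathbb R}\sqrt{m_\alpha(X-c)\,m_\beta(c)}\,dc .\label{nu2}
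\end{gather}
\end{lem}

\begin{proof}
Choose a smooth real $\phi$ supported in $[0,X]$, each derivative of which is bounded independently of $T$, such that $\sum_{j\in\mathbb Z}\phi(u+j(X-1))^2=1$. With $t_j=2\pi j/(X-1)$, the functions $(X-1)^{-1/2}\phi(u)e^{it_ju}$ are orthonormal. Let $E$ be the span of those with $T+\sqrt T\le t_j\le2T-\sqrt T$, so that $\dim E\sim TX/2\pi$. For $g\in E$ with $\|g\|=1$, put
\[ \hat g(s)=\int g(u)e^{-(s-1/2)u}du,\qquad h(s)=\hat g(s)\,\overline{\hat g(1-\bar s)} . \]
For $|\sigma|\le2$ and $t\notin(T+1,2T-1)$, the function $h$ is negligible and decays rapidly in $t$. All estimates below are uniform in $g$.

We impose linear conditions at the zeros with ordinate in $(T,2T]$. At a critical zero of multiplicity $m$, we require $\hat g$ to vanish to order $\lceil m/2\rceil$. For a pair $\rho\ne1-\bar\rho$ of zeros of multiplicity $m$, we require $\hat g$ to vanish to order $m$ at one of the two. There are $(N(T)+N^{\odd}(T))/2$ conditions. They define a subspace $E_0$, whose dimension $\nu$ satisfies \eqref{nu1}.

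Let $g\in E_0$ have norm one. Then $Yh$ is holomorphic for $T<t\le2T$. There are $T_1\in(T,T+1]$ and $T_2\in[2T-1,2T]$ with $L(\sigma+iT_j)\gg T^{-O(1)}$ for $-1\le\sigma\le2$; the proof of \cite[Theorem 9.7]{Tit} applies without change. Apply Cauchy's theorem to $Yh$ on the rectangle $[-\frac14,\frac54]\times[T_1,T_2]$. The horizontal sides are negligible. By \eqref{sym}, the value of $Yh$ at $-\frac14+it$ is the conjugate of the value of $(1-Y)h$ at $\frac54+it$. Since $\int h(\frac54+it)\,dt=2\pi$, we obtain
\begin{equation}\label{one}
2\re\frac1{2\pi}\int\Omega(t/T)\,(Yh)(\tfrac54+it)\,dt=1+o(1).
\end{equation}

By Plancherel's theorem $\int|h(\frac54+it)|\,dt\ll e^{3X/4}=o(T)$, so the error in \eqref{YU} may be dropped. Write $U_t/L=\sum y_t(n)n^{-s}$ and
\[ k_n(u)=\frac1{2\pi}\int\Omega(t/T)y_t(n)n^{-1/2-it}e^{itu}dt . \]
The expression following $2\re$ in \eqref{one} becomes
\[ \sum_n\iint g(v)\overline{g(u)}\,e^{\frac34(u-v-\log n)}k_n(u-v)\,du\,dv . \]
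By \eqref{local}, the terms with $\log n>X+1$ are negligible in total. In the other terms, replacing the exponential by $1$ costs $\ll T^{-1}\sum_{n\le eT^{1+w}}n^{-1/2+\varepsilon}=o(1)$. Using \eqref{agree} and \eqref{local} once more, we conclude that
\[ 2\re\iint g(v)\overline{g(u)}\,(\alpha-\alpha*\beta)(u-v)\,du\,dv=1+o(1). \]

Since $1-w>(1+w)/2$, the kernel is negligible for $u-v\le X/2$. We may thus restrict the integral to $0\le v\le X/2\le u\le X$. Apply Lemma \ref{lin} with $H_1=L^2[0,X/2]$ and $H_2=L^2[X/2,X]$, where $\mathbf Y_2$ and $\mathbf Y_1$ have kernels $\alpha(u-v)$ and $-(\alpha*\beta)(u-v)$. Clearly $\|\mathbf Y_2\|_2^2\le\int_0^Xm_\alpha$. Also $-\mathbf Y_1$ is the integral over $c\in\mathbb R$ of the rank one operators with kernels $\alpha(u-c)\beta(c-v)$, which have norm at most $(m_\alpha(X-c)m_\beta(c))^{1/2}$. This proves \eqref{nu2}.
\end{proof}

\section{Evaluation of the Diagonal Terms}\label{sec3}

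The next lemma is a Selberg sieve calculation, done by the Fourier method of \cite{GT}.

\begin{lem}\label{diag}
For real $G\in C_c^\infty(\mathbb R^2)$, let $c(n)=\sum_{ml=n}\mu_f(m)\lambda(l)G\bigl(\frac{\log m}\LL,\frac{\log l}\LL\bigr)$. Uniformly for $G$ in a bounded subset of $C_c^\infty(\mathbb R^2)$,
\[ \sum_n\frac{|c(n)|^2}n=G(0,0)^2+\int_0^\infty\!\!\int_0^\infty(\partial_aG-\partial_bG)^2\,da\,db+o(1). \]
\end{lem}

\begin{proof}
Write $G(a,b)=\iint\widetilde G(u,v)e^{-ua-vb}\,|du|\,|dv|$, where $u,v$ run over the line $\re z=1$ and $\widetilde G$ decays rapidly. The sum equals the integral of $\widetilde G(u,v)\widetilde G(u',v')Z$, where $Z$ is an Euler product with local factors
\[ 1+\frac{|\lambda(p)|^2}p\bigl(p^{-v/\LL}-p^{-u/\LL}\bigr)\bigl(p^{-v'/\LL}-p^{-u'/\LL}\bigr)+O(p^{-2}). \]
Trivially $Z\ll\LL^{16}$, so we may assume that all four variables are $O(\LL^{1/2})$.

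By Rankin--Selberg theory, $z(u)=\prod_p(1+|\lambda(p)|^2p^{-1-u/\LL})\sim c_f\LL/u$ in this range, with $c_f>0$. Compare $Z$ with $z(u+u')z(v+v')/(z(u+v')z(v+u'))$. The quotient of the local factors is $1+O(p^{-2})$. It tends to $1$ for each fixed $p$, because both factors equal $1$ when the variables vanish. Hence
\[ Z\sim\frac{(u+v')(v+u')}{(u+u')(v+v')}=1+\frac{(u-v)(u'-v')}{(u+u')(v+v')}. \]
Writing $1/(u+u')=\int_0^\infty e^{-(u+u')a}da$, and likewise for $v+v'$, gives the lemma.
\end{proof}

\section{Shifted Convolutions and Proof of Theorem \ref{thm3}}\label{sec4}

\subsection{Spectral results}
Let $(u_j)$ be an orthonormal basis of Maass cusp forms for $\Gamma_0(q)$, with eigenvalues $\frac14+t_j^2$ and Fourier expansions
\[ u_j(x+iy)=\sqrt y\sum_{h\ne0}\rho_j(h)K_{it_j}(2\pi|h|y)e^{2\pi ihx}. \]
For an exceptional eigenvalue we write $\sigma_j=|t_j|$. We use the following results of Deshouillers and Iwaniec \cite[Theorems 2 and 7]{DI}. For $V,H,Q,Z\ge1$,
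\begin{gather}
\sum_{|t_j|\le V}\frac1{\cosh\pi t_j}\Bigl|\sum_{H\le h<2H}b_h\rho_j(h)\Bigr|^2\ll\Bigl(V^2+\frac{H^{1+\varepsilon}}q\Bigr)\sum|b_h|^2,\label{DI2}\\
\sum_{q\le Q}\ \sum_{j\ \mathrm{exc.}}Z^{2\sigma_j}\Bigl|\sum_{1\le h\le H}\rho_j(h)\Bigr|^2\ll(QH)^\varepsilon\bigl(Q+H+\sqrt{HZ}\bigr)H .\label{DI7}
\end{gather}
The bound \eqref{DI2} also holds for the continuous spectrum.

We also use the theorems of Kim and Sarnak \cite{KS} and of Deligne in the following form. Let $\Gamma=\Gamma_0(D^2)$ and $(n,D)=1$. The Hecke operator which averages over $\Gamma\,\mathrm{diag}(1,n)\,\Gamma$ has norm $\ll n^{-25/64+\varepsilon}$ on the functions of mean zero in $L^2(\Gamma\backslash\mathrm{SL}_2(\mathbb R))$.

Below, $m_1,m_2$ are not divisible by $p^2$ for any $p\mid D$, as holds on the support of $\mu_f$. Put
\[ F(z)=F^{m_1,m_2}(z)=(m_1m_2)^{k/2}y^kf(m_1z)\overline{f(m_2z)}=\sum_hF_h(y)e^{2\pi ihx}. \]
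With $n_i=m_il_i$, we have
\begin{equation}\label{Fh}
F_h(y)=\sqrt{m_1m_2}\;y^k\sum_{n_1-n_2=h}\lambda(l_1)\overline{\lambda(l_2)}(n_1n_2)^{\frac{k-1}2}e^{-2\pi(n_1+n_2)y}.
\end{equation}
The function $F$ is invariant under $\Gamma_0(q)$, where $q=Dm_1m_2$. If $\varphi$ is the lift of $f$ to $\mathrm{SL}_2(\mathbb R)$ and $\delta_m=\mathrm{diag}(m^{1/2},m^{-1/2})$, then $F(g)=\varphi(\delta_{m_1}g)\overline{\varphi(\delta_{m_2}g)}$. Hence $\Delta^jF$ and $(y\partial_y)^jF$ are $O_j(1)$, uniformly in $m_1,m_2$.

\subsection{The exceptional spectrum}
We first show that $F$ has little mass on the exceptional spectrum.

\begin{lem}\label{mix}
If $(m_1,m_2)=1$, then $\displaystyle\sum_{j\ \mathrm{exc.}}|\langle F,u_j\rangle|^2q^{25\sigma_j/32}\ll q^{1+\varepsilon}$.
\end{lem}

\begin{proof}
Let $r\ge0$ and $a=\mathrm{diag}(e^{r/2},e^{-r/2})$. Let $C(r)$ be the mean of $F(ga)\overline{F(g)}$ over $\Gamma_0(q)\backslash\mathrm{SL}_2(\mathbb R)$. We have
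\[ F(ga)\overline{F(g)}=\Psi(\delta_{m_1}g)\overline{\Psi(\delta_{m_2}g)},\qquad\Psi(g)=\varphi(ga)\overline{\varphi(g)}. \]
The function $\Psi$ is $\Gamma_0(D)$-invariant and bounded uniformly in $r$. Its mean is a matrix coefficient of a lowest weight vector, and equals a constant times $\cosh(r/2)^{-k}$.

Write $m_i=b_im_i'$ with $b_i\mid D$ and $(m_i',D)=1$. The functions $\Psi_i(g)=\Psi(\delta_{b_i}g)$ are $\Gamma$-invariant. Substituting $g\mapsto\delta_{m_2'}^{-1}g$ shows that $C(r)=\langle\mathcal T\Psi_1,\Psi_2\rangle$ for the probability measure, where $\mathcal T$ averages over
\[ \Gamma\,\mathrm{diag}(m_1',m_2')\,\Gamma=\Gamma\,\mathrm{diag}(1,m_1'm_2')\,\Gamma . \]
Thus $C(r)\ll e^{-r}+q^{-25/64+\varepsilon}$.

On the other hand, averaging over circles of radius $r$ acts on the spectral parameter $t$ by the factor
\[ \frac1{2\pi}\int_0^{2\pi}(\cosh r+\sinh r\cos\psi)^{-1/2+it}\,d\psi . \]
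This is $O((1+r)e^{-r/2})$ for real $t$. It is at least $e^{(\sigma_j-1/2)r}$ for an exceptional eigenvalue, and it is $1$ on constants. The volume is $\ll q^{1+\varepsilon}$, so the spectral expansion of $C(r)$ gives
\[ \sum_{j\ \mathrm{exc.}}|\langle F,u_j\rangle|^2e^{\sigma_jr}\ll q^{1+\varepsilon}\bigl(1+r+e^{r/2}q^{-25/64}\bigr). \]
Take $e^r=q^{25/32}$.
\end{proof}

\begin{lem}\label{shift}
Let $1\le Q\le T^{1/2}$, $T^{-\varepsilon}\le H\le T$, $x\asymp1/H$ and $y\asymp1/(HT)$. Then
\[ \sum_{\substack{(m_1,m_2)=1\\Q\le m_1m_2<2Q}}\Bigl|\sum_{0<|h|\le HT^\varepsilon}F_h(y)e^{-ihx}\Bigr|
\ll T^{O(\varepsilon)}\frac{Q}{\sqrt T}\Bigl(Q+H+\sqrt{HT}\,Q^{-25/128}\Bigr)^{1/2}. \]
\end{lem}

\begin{proof}
Conjugating and exchanging $m_1,m_2$ reduces us to $h>0$. It suffices to treat a block $H_1\le h<2H_1$ with $1\le H_1\le HT^\varepsilon$. Each level $q\asymp Q$ arises from $O(T^\varepsilon)$ pairs. The spectral expansion gives
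\[ F_h(y)=\sqrt y\sum_j\langle F,u_j\rangle\rho_j(h)K_{it_j}(2\pi hy)+(\text{continuous spectrum}). \]
For $0<z\ll1$, the Mellin--Barnes integral for $K_{it}$ gives
\[ |K_{it_j}(z)|+|zK_{it_j}'(z)|\ll\begin{cases}(1+|t_j|)^2e^{-\pi|t_j|/2}z^{-\varepsilon}&\text{if $t_j$ is real},\\ z^{-\sigma_j-\varepsilon}&\text{if $t_j$ is exceptional}.\end{cases} \]
Also $hx\ll T^\varepsilon$. Partial summation thus removes the factor $K_{it_j}(2\pi hy)e^{-ihx}$, at the cost of these bounds and a factor $T^{O(\varepsilon)}$. What remains is an average of sums $\Sigma_j=\sum_{H_1\le h\le H_2}\rho_j(h)$ over $H_2\le2H_1$, with $H_2$ independent of $q$ and $j$.

Since every $\Delta^iF$ is bounded, $\sum_j(1+|t_j|)^{20}|\langle F,u_j\rangle|^2\ll q^{1+\varepsilon}$, and likewise for the continuous spectrum. By Cauchy's inequality and \eqref{DI2}, the real spectral parameters contribute in total
\[ \ll T^{O(\varepsilon)}\sqrt y\,Q\,\bigl((Q+H_1)H_1\bigr)^{1/2}. \]

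For the exceptional ones put $Z=HT/(H_1Q^{25/64})$, which is at least $1$. Then
\[ (H_1y)^{-\sigma_j}\ll q^{25\sigma_j/64}Z^{\sigma_j}. \]
Apply Cauchy's inequality in $q$ and $j$ together. By Lemma \ref{mix} and \eqref{DI7}, the contribution is
\[ \ll T^{O(\varepsilon)}\sqrt y\,Q\Bigl(\sum_{q\ll Q}\sum_{j\ \mathrm{exc.}}Z^{2\sigma_j}|\Sigma_j|^2\Bigr)^{1/2}
\ll T^{O(\varepsilon)}\sqrt y\,Q\Bigl(\bigl(Q+H_1+\sqrt{H_1Z}\bigr)H_1\Bigr)^{1/2}. \]
Since $yH_1\ll T^{-1+\varepsilon}$ and $\sqrt{H_1Z}=\sqrt{HT}\,Q^{-25/128}$, the lemma follows.
\end{proof}

\subsection{Proof of Theorem \ref{thm3}}
Fix a small $\varepsilon>0$, and an integer $J$ which is large in terms of $\varepsilon$. As in Karamata's method, Weierstrass' theorem provides a polynomial $p$ such that
\[ W_1(u)=u^{k-1}(1-e^{-u})^Je^{-u}p(e^{-u})=u^{k-1}\sum_{j\ge1}c_je^{-ju} \]
majorizes $W$ on $(0,\infty)$, with $\int_0^\infty(W_1-W)$ as small as we wish. We may replace $W$ by $W_1$.

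Open the square. The diagonal contributes at most $(C\int W_1+o(1))T$, since the range $|\log(t/T)|>\LL^{1/2}$ contributes $o(T)$ by the bound $a_t(n)\ll d_4(n)$. It remains to show that the other terms contribute $o(T)$.

For $n_1=m_1l_1\ne n_2=m_2l_2$, the coefficient $\mu_f(m_1)\lambda(l_1)\overline{\mu_f(m_2)\lambda(l_2)}$ is multiplied by
\[ I=\frac1{\sqrt{n_1n_2}}\int_0^\infty W_1(t/T)v_{m_1}(t/n_1)\overline{v_{m_2}(t/n_2)}(n_1/n_2)^{-it}dt. \]
Put $n=(n_1+n_2)/2$, $h=n_1-n_2$ and $V=v_{m_1}\overline{v_{m_2}}$. We compare $I$ with
\[ I'=\Bigl(\frac{\sqrt{n_1n_2}}n\Bigr)^{k-1}\int_0^\infty W_1(nx/T)V(x)e^{-ihx}dx . \]
Both are exponentially small when $n>T^{1+w+\varepsilon}$. Since $W_1$ vanishes to order $J$ at $0$, we may integrate by parts $J$ times, and both are negligible when $|h|>nT^{-1+\varepsilon}$. In the remaining range, the substitution $t=nx$ gives $I-I'\ll T^{O(\varepsilon)}/n$. Replacing $I$ by $I'$ everywhere therefore costs $O(T^{w+O(\varepsilon)})$.

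By \eqref{Fh}, the resulting sum is a fixed finite linear combination, over $j$, of
\begin{equation}\label{ray}
T\sum_{m_1,m_2\le T^\theta}\frac{\mu_f(m_1)\overline{\mu_f(m_2)}}{\sqrt{m_1m_2}}\int_0^\infty V(x)\sum_{h\ne0}F^{m_1,m_2}_h\Bigl(\frac{jx}{4\pi T}\Bigr)e^{-ihx}\,\frac{dx}x .
\end{equation}
If $d=(m_1,m_2)$, then $F^{m_1,m_2}(z)=F^{m_1/d,m_2/d}(dz)$. The substitution $x\mapsto x/d$ thus reduces us to coprime pairs, with an extra factor $1/d$ and a weight supported in $[T^{-w},T]$.

Split this weight smoothly into ranges $x\asymp1/H$ with $H\ll T^w$. Since $(y\partial_y)^iF_h\ll_i1$, integration by parts shows that the terms with $|h|>HT^\varepsilon$ are negligible. We apply Lemma \ref{shift} for each $x$, with $Q\le T^{2\theta}$. It shows that \eqref{ray} is
\[ \ll T^{1+O(\varepsilon)}\max_{Q\le T^{2\theta}}\Bigl(\frac{Q^2}T+\frac{QT^w}T+Q^{103/128}T^{(w-1)/2}\Bigr)^{1/2}. \]
As $2\theta<1/2$ and $w<25/128$, this is $o(T)$ for small $\varepsilon$. \qed

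\section{Proof of Theorems \ref{thm1} and \ref{thm2}}\label{sec5}

\begin{lem}\label{mass}
For fixed $x\le w$ and fixed $0\le c<1/2$,
\[ m_\alpha((1+x)\LL)\le\bigl((1+2\eta)\mathcal A(x)+o(1)\bigr)\frac T{2\pi},\qquad
m_\beta(c\LL)\le\bigl((1+2\eta)\mathcal B(c)+o(1)\bigr)\frac T{2\pi}. \]
\end{lem}

\begin{proof}
Take a small $\delta>0$ and a smooth $\omega:\mathbb R\to[0,1]$ which is $1$ on $(-\infty,x+\delta]$ and $0$ on $[x+2\delta,\infty)$. Multiply the $n$th coefficient of $A_t^\flat$ by $\omega(\log(n/\tau)/\LL)$. By \eqref{local}, this changes $\alpha(u)$ negligibly for $u\le(1+x)\LL$.

The new coefficients are the $a_t(n)$ of Theorem \ref{thm3}, with $w+3\delta$ in place of $w$ and
\[ v_m(\xi)=P\Bigl(\frac{\log m}\LL\Bigr)R\Bigl(-\frac{\log(c_1m\xi)}\LL\Bigr)\omega\Bigl(-\frac{\log(c_1\xi)}\LL\Bigr),\qquad c_1=\frac{\sqrt D}{2\pi}. \]
Apply Lemma \ref{diag} to a function $G$ which equals $P(a)R(b-b_0)\omega(a+b-b_0)$ for $a,b\ge0$, where $b_0=(\log\tau)/\LL=1+o(1)$. We have $G(0,0)=0$, and $\partial_a-\partial_b$ annihilates the last factor. Hence
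\[ \sum_n|a_t(n)|^2/n\le\mathcal A(x+2\delta)+o(1). \]
Theorem \ref{thm3} and Plancherel's theorem give the first bound on letting $\delta\to0$.

For $\beta$ we argue in the same way, with $c$ in place of $x$ and $G=P(a)\omega(a+b)$. The polynomial has length at most $T^{1/2}$, so only the diagonal contributes. The term $G(0,0)^2=1$ in Lemma \ref{diag} comes from $n=1$, which is absent from $B$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm2}]
In the last integral in \eqref{nu2}, the ranges $c<0$ and $c>2w\LL+O(1)$ are negligible. The functions $m_\alpha,m_\beta$ are increasing, so Lemma \ref{mass} bounds them by $O(T)$ on the remaining ranges. By Lemma \ref{mass} and the reverse Fatou lemma, the two integrals in \eqref{nu2} are at most
\[ \bigl((1+2\eta)S_2+o(1)\bigr)\frac{T\LL}{2\pi}\quad\text{and}\quad\bigl((1+2\eta)S_1+o(1)\bigr)\frac{T\LL}{2\pi}. \]
Since $\kappa$ is the positive solution of $\kappa=\sqrt{\kappa S_2}+S_1$, it follows that $\nu\le((1+2\eta)\kappa+o(1))T\LL/2\pi$. Insert this in \eqref{nu1}, use $N(T)/2\sim T\LL/2\pi$, and let $\eta\to0$.
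\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Take $w=0.178$. Let $R(2wy-w)=R_0(y)=3y^2-2y^3$ for $0\le y\le1$. Let $P(2wa)$ be $1$ for $a\le0.6$, $0$ for $a\ge0.7$, and linear in between. Then $\theta_0=0.2136$ and $\theta=0.2492$, so \eqref{range} holds. These functions are only Lipschitz. Convolving with a narrow even bump function changes $w,\theta_0,\theta,S_1,S_2$ by as little as we wish, so we may compute with them.

For $0\le z\le1$ put
\begin{align*}
I_0(z)&=\int_0^z(z-y)R_0'^2\,dy=3z^4-\tfrac{18}5z^5+\tfrac65z^6,\\
I_1(z)&=\int_0^z2(z-y)R_0R_0'\,dy=\tfrac95z^5-2z^6+\tfrac47z^7,\\
I_2(z)&=\int_0^z(z-y)R_0^2\,dy=\tfrac3{10}z^6-\tfrac27z^7+\tfrac1{14}z^8 .
\end{align*}
Integrating first in $b$ and putting $z=1-a/2w$, we find
\[ \frac{S_2}{2w}=\int_{0.4}^1I_0(z)\,dz+\int_{0.3}^{0.4}\Phi(z)\,dz,\qquad
\Phi=100\bigl((z-0.3)^2I_0+(z-0.3)I_1+I_2\bigr). \]
The first integral is less than $0.16747$. Each $I_i$ is nonnegative, increasing and convex, so $\Phi$ is convex on $[0.3,0.4]$. Its values, rounded up, are as follows.
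\begin{center}
\begin{tabular}{||c||c|c|c||}\hline
$z$&$0.30$&$0.35$&$0.40$\\\hline
$\Phi(z)$&$0.01610$&$0.07618$&$0.23737$\\\hline
\end{tabular}
\end{center}
The trapezoidal rule bounds the second integral by $0.01015$. Hence $S_2/2w<0.1777$.

Next, with $z=1-c/2w$,
\[ \frac{S_1}{2w}=\int_{0.3}^{0.4}\sqrt{50I_0(z)}\,(0.4-z)\,dz+\int_0^{0.3}\sqrt{I_0(z)(3.5-10z)}\,dz . \]
For $0\le z\le0.4$ we have $I_0(z)\le3\psi(z)^2$, where $\psi(z)=z^2(1-0.58z)$. The first integral is therefore at most
\[ \sqrt{150}\int_{0.3}^{0.4}\psi(z)(0.4-z)\,dz<0.005504. \]
By Cauchy's inequality, the second is at most
\[ \Bigl(3\int_0^{0.3}\psi(z)\,dz\int_0^{0.3}\psi(z)(3.5-10z)\,dz\Bigr)^{1/2}=(3\cdot0.0078255\cdot0.00995805)^{1/2}<0.015291 . \]
Thus $S_1/2w<0.0208$. It follows that $\kappa/2w<0.21732$, and
\[ w-\kappa>0.356\,(0.5-0.21732)>0.1006 .\qedhere \]
\end{proof}

\end{document}
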